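\documentclass[11pt, a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{A Tsen--Lang theorem for affinoid curves}
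\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The function field of an algebraic curve over a $C_i$ field is known to be $C_{i+1}$. We prove the same for the field of meromorphic functions on an affinoid curve, when the base field has a dense subfield of transcendence degree $\leq i$ over an algebraically closed field of characteristic $0$. No condition is placed on the degree or the singularities of the forms. In particular, the fraction field of $\C[y][[t]]$ is $C_2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a field and let $i \geq 0$ be an integer. We say that $L$ is $C_i$ if every form of degree $d \geq 1$ over $L$ in more than $d^i$ variables has a non-trivial zero. By the work of Tsen, Lang and Nagata (see \cite{Lang} and \cite{Nagata}), an extension of transcendence degree $j$ of a $C_i$ field is $C_{i+j}$. A result of Greenberg (see \cite{Greenberg}) shows that $L((t))$ is $C_{i+1}$ if $L$ is $C_i$.

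Now suppose that $L$ is complete with respect to a non-archimedean absolute value. One may ask whether the theorem of Tsen and Lang remains true for analytic curves over $L$. For projective curves there is nothing to prove, since their meromorphic functions are rational. For affinoid curves, the field in question is a finite extension of $\Frac L\langle y \rangle$, which has infinite transcendence degree over $L$. The classical proof compares the numbers of unknowns and equations for a polynomial solution of bounded degree, and this count is no longer available. The first example to keep in mind is $L = \C((t))$, for which $\Frac L\langle y \rangle = \Frac \C[y][[t]]$.

Such fields are basic in the theory of patching, and some consequences of the expected $C_{i+1}$ property are known for them. Diagonal forms can be studied by absorbing units through the Weierstrass preparation theorem, a method of Choi, Dai, Lam and Reznick (see \cite{CDLR}). The closest earlier work that we know is that of Harbater, Hartmann and Krashen (see \cite{HHK}), who obtained results on the $u$-invariant and the period-index problem for these fields when $L$ is discretely valued. These methods do not reach general forms of degree $\geq 3$, which have moduli. Recent work on the $C_i$ property, such as \cite{GK} and \cite{Beraldo}, is concerned with henselian valued fields and with algebraic function fields.

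Our main result is as follows:

\begin{theorem}
\label{main theorem}
Let $L$ be a complete non-archimedean field. Assume that $L$ has a dense subfield of transcendence degree $\leq i$ over an algebraically closed field of characteristic $0$. Then the fraction field of any one-dimensional integral $L$-affinoid algebra is $C_{i+1}$.
\end{theorem}

The hypothesis holds for $\C(x_1, \ldots, x_{i-1})((t))$. It also holds for the completed residue field of any point on the analytification of an $i$-dimensional variety over $\C_p$, so the residue characteristic may be positive. The bound cannot be improved. For instance, the form $\sum_{0 \leq a,b < d} t^a y^b u_{ab}^d$ in $d^2$ variables has no non-trivial zero over $\C((y))((t))$, and this field contains $\C[y][[t]]$.

The theorem rests on two results. The first, Proposition \ref{proposition subfamily}, replaces a family of singular hypersurfaces by a family of rationally connected varieties which still has the points provided by the Tsen--Lang count. It is an analogue, for bases of dimension $\geq 2$, of results of Graber, Harris, Mazur and Starr \cite{GHMS} and of Hogadi and Xu \cite{HX}. The second, Theorem \ref{theorem uniform}, is a form of Hensel's lemma for rationally connected varieties in which the required precision does not depend on the point that we start from.

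In Section \ref{section preliminaries}, we outline the argument and list the facts that it uses. Proposition \ref{proposition subfamily} is proved in Section \ref{section lifts}. Theorems \ref{theorem uniform} and \ref{main theorem} are proved in Section \ref{section affinoid}.

\begin{notation} \mbox{}
\begin{enumerate}
\item We denote by $k$ an algebraically closed field of characteristic $0$. Rationally connected varieties are understood to be geometrically irreducible.
\item We denote by $L$ a field of characteristic $0$, complete with respect to a non-trivial non-archimedean absolute value, and by $L^\circ$ its valuation ring. We fix $\pi \in L$ with $0 < |\pi| < 1$. We put $A = L^\circ\langle y \rangle$ and $K = \Frac A$.
\item Let $W$ be an irreducible $k$-variety and let $k \subset \Lambda \subset \Omega$ be fields. A point $w \in W(\Omega)$ is \emph{generic over $\Lambda$} if $\trdeg(w/\Lambda) := \trdeg(\Lambda(w)/\Lambda)$ is equal to $\dim W$.
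\end{enumerate}
\end{notation}

\section{Preliminaries}
\label{section preliminaries}

We begin with an informal account of the proof.

A form over $K$ is obtained from an algebraic family $X \to \A^r$ by substituting a tuple $\tau \in A^r$ for the parameters. For any non-zero $g \in A$ and any $M$, Weierstrass division provides a tuple of polynomials $\tau'$ that is congruent to $\tau$ modulo $g^M$. (This is a familiar way of making a map polynomial without disturbing it along a given divisor; see, for example, \cite{BR}.) The fibre over $\tau'$ has a rational point by the theorem of Tsen and Lang, and we would like to deform this point to the fibre over $\tau$. The usual form of Hensel's lemma allows this only if $M$ is large compared with the height of the point. However, increasing $M$ increases the degree of $\tau'$, and with it the height.

When the fibres are smooth and rationally connected, we can break this circle. The obstruction to the deformation lies in the first cohomology of a formal model of the disc. We remove it by allowing the point to travel along rational curves near finitely many points of the special fibre. This adapts the technique of attaching teeth to a comb, from \cite{KMM} and \cite{GHS}. The number of teeth depends on the point. What matters is that they can all be taken from a bounded family, so that the loss of precision does not.

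A singular hypersurface may have all its rational points on subvarieties that are not rationally connected. To deal with this, we consider subfamilies of $X$ which still have enough points over polynomial tuples. We show that those of the smallest possible dimension are rationally connected.

\subsection{Rational curves}

\begin{fact}[See {\cite{GHS}} and {\cite[IV.5]{Kollar-book}}]
\label{fact GHS}
A smooth, proper, rationally connected variety over the function field of a curve over $k$ has a rational point. A smooth, proper, geometrically irreducible variety over a field of characteristic $0$ admits a dominant rational map, with rationally connected general fibres, to a variety that is not uniruled.
\end{fact}

\begin{fact}[See {\cite[Section 3]{GHMS}}]
\label{fact bend and break}
Let $Q \to \Gamma$ be a projective morphism to a smooth curve over $k$. If a positive-dimensional family of sections passes through a point $q \in Q$, then $q$ lies on a rational curve contained in a fibre.
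\end{fact}

\begin{fact}[See {\cite[V.2.9]{Kollar-book}}]
\label{fact degree bound}
Let $W$ be an irreducible closed subvariety of dimension $e$ in a projective space. If two general points of $W$ lie on an irreducible curve of degree $\leq \delta$ in $W$, then $\deg W \leq \delta^e$.
\end{fact}

\begin{fact}[See {\cite{HX}}]
\label{fact HX}
Over a field of characteristic $0$, the special fibre of a projective degeneration of smooth, rationally connected varieties contains a rationally connected subvariety defined over that field.
\end{fact}

A field $\kappa$ is \emph{large} if the $\kappa$-points are Zariski dense in every irreducible $\kappa$-variety that has a smooth $\kappa$-point.

\begin{fact}[See {\cite[Theorem 1.4, Remark 1.10 and 2.3]{Kollar-local}}]
\label{fact large}
A field with a non-trivial henselian valuation is large. Let $Y$ be a smooth, proper, rationally connected variety over a large field $\kappa$ of characteristic $0$, and let $s \in Y(\kappa)$. Then there is a $\kappa$-morphism $\phi: \PP^1 \to Y$ such that $\phi(0) = s$ and $\phi^*T_Y$ is ample.
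\end{fact}

\subsection{Valued fields and the unit disc}

\begin{fact}[See {\cite{MB}}]
\label{fact closed image}
If $Z \to V$ is a proper morphism of schemes of finite type over $L$, the image of $Z(L)$ is closed in $V(L)$ for the topology of the absolute value.
\end{fact}

Let $\mathbb{D}$ be the closed unit disc over $L$, regarded as a Berkovich space. It is compact, and its local rings are fields or discrete valuation rings.

\begin{fact}[See {\cite[Theorems 2.1.5 and 2.3.3]{Berkovich}}]
\label{fact henselian}
For $x \in \mathbb{D}$, the ring $\cO_x^+ = \{f \in \cO_{\mathbb{D},x} : |f(x)| \leq 1\}$ is a henselian valuation ring.
\end{fact}

\begin{fact}[See {\cite[Section 4]{BL}}]
\label{fact models}
Suppose that we are given finitely many strictly affinoid domains in $\mathbb{D}$ and finitely many power-bounded functions on each. Then there is an admissible formal blowup $S \to \Spf A$ such that the domains are the generic fibres of open subsets of $S$, on which the given functions are regular. We may take $S$ to dominate any given admissible blowup.
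\end{fact}

The special fibre of such an $S$ is of pure dimension $1$. We write $S_n$ for the scheme $S \otimes L^\circ/\pi^n$.

\section{Lifts of polynomial maps}
\label{section lifts}

We fix an integer $n \geq 2$ and variables $x = (x_1, \ldots, x_n)$. We also write $x' = (x_1, \ldots, x_{n-1})$ and $y = x_n$. For a tuple $D = (D_1, \ldots, D_n)$ of positive integers, let $V_D$ be the affine space of $r$-tuples of polynomials of degree $< D_a$ in $x_a$ for every $a$. Here $r \geq 1$.

Let $X$ be a closed subset of $\A^r_k \times \PP^N_k$, let $\Omega \supset k$ be a field and let $\tau \in V_D(\Omega)$. A \emph{lift} of $\tau$ is a point $\sigma = (\tau, u)$ of $X(\Omega(x))$, where $u$ is a non-zero tuple of polynomials. For a positive integer $C$, we say that it has \emph{degree $\leq CD$} if $\deg_{x_a} u \leq CD_a$ for every $a$. We say that $X$ is \emph{$(C,D)$-good} if every $\tau \in V_D(k)$ has such a lift. We say that $X$ is \emph{good} if, for some $C$, it is $(C,D)$-good for all $D$.

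The lifts of degree $\leq CD$ form a projective scheme over $V_D$, and $X$ is $(C,D)$-good exactly when this scheme surjects onto $V_D$. Thus, the condition can be tested at a generic $\tau$, and it is unchanged by passing to a larger algebraically closed field. If $X$ is $(C,D)$-good, so is one of its irreducible components.

\subsection{Degenerations}

The valuations in this subsection are auxiliary ones, and they are all trivial on $k$.

\begin{lemma}
\label{lemma teeth}
Let $E \supset k$ be a valued field and let $s \neq 0$ be an element of positive valuation. Let $c_1, \ldots, c_m \in k$ be distinct. Let $\tau_1, \ldots, \tau_m \in E[z]^r$ have integral coefficients and degree $< \delta$, and put
\begin{equation}
\label{equation teeth}
\tau(y) = \sum_{l=1}^m \tau_l\Big(\frac{y - c_l}{s}\Big) \prod_{l' \neq l} \Big(\frac{y - c_{l'}}{c_l - c_{l'}}\Big)^{\delta}.
\end{equation}
Then $\deg \tau < m\delta$, and $\tau(c_l + sz)$ is integral with the same reduction $\ov\tau_l$ as $\tau_l$. If $(\tau, u) \in X(E(y))$ with $u \in E[y]^{N+1}$, the reductions $\ov u_l$ of suitable scalar multiples of $u(c_l + sz)$ give lifts of the $\ov\tau_l$, and $\sum_l \deg \ov u_l \leq \deg u$.
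\end{lemma}

\begin{proof}
After the substitution $y = c_l + sz$, every term of \eqref{equation teeth} other than the $l$-th is divisible by $s^{\delta - (\delta - 1)}$. This proves the first statement. We scale $u(c_l + sz)$ so that it is integral with non-zero reduction. Since $X$ is defined over $k$, this reduction is a lift of $\ov\tau_l$.

Let $f$ be a general $k$-linear combination of the entries of $u$. For each $l$, the same combination of the entries of $\ov u_l$ has degree $\deg \ov u_l$. This is therefore the number of roots of $f$, in a valued algebraic closure of $E$, in the disc $|y - c_l| \leq |s|$. These $m$ discs are disjoint.
\end{proof}

We write $D[m]$ for $(D_1, \ldots, D_{n-1}, mD_n)$.

\begin{lemma}
\label{lemma independence}
Let $j \geq 0$ and $m > j(CD_n + 1)$. Let $\tau \in V_{D[m]}(\Omega)$ be generic over $k$, with a lift $\sigma$ of degree $\leq CD[m]$. Let $\Lambda \subset \Omega$ have transcendence degree $\leq j$ over $k$. Then there are fields $k \subset \ov\Lambda \subset \ov\Omega$, a point $\ov\tau \in V_D(\ov\Omega)$ that is generic over $\ov\Lambda$, and a lift $\ov\sigma$ of $\ov\tau$ of degree $\leq CD$, such that
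\[
\trdeg(\ov\sigma/\ov\Lambda(x)) \leq \trdeg(\sigma/\Lambda(x)).
\]
\end{lemma}

\begin{proof}
Let $s$ be transcendental over $\Omega$. Formula \eqref{equation teeth}, with $\delta = D_n$, defines a $k(s)$-linear map $V_D^m \to V_{D[m]}$. It is injective by Lemma \ref{lemma teeth}, and hence bijective. So $\tau$ comes from a tuple $(\tau_1, \ldots, \tau_m)$ whose coefficients are algebraically independent over $k(s)$. We give the field that they generate over $k(s)$ the $s$-adic Gauss valuation, and extend this valuation to $\Omega(s)$. Let $\ov\Omega$ and $\ov\Lambda$ be the residue fields of $\Omega(s)$ and $\Lambda(s)$.

The tuple $(\ov\tau_1, \ldots, \ov\tau_m)$ is generic over $k$, and $\trdeg(\ov\Lambda/k) \leq j$. Thus, at least $m - j$ of the $\ov\tau_l$ are generic over $\ov\Lambda$. We apply Lemma \ref{lemma teeth} to $E = \Omega(s)(x')$ with the Gauss valuation. The scalars may be taken in $\Omega(s)$, so the degrees in $x'$ do not increase. Among the $m-j$ indices above, there is one for which
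\[
\deg_z \ov u_l \leq \frac{CmD_n}{m - j} < CD_n + 1.
\]
We take $\ov\sigma = (\ov\tau_l, \ov u_l)$. This is the reduction of $\sigma$ for the Gauss valuation in the variables $(x', z)$, under which $\Lambda(s)(x) = \Lambda(s)(x', z)$ has residue field $\ov\Lambda(x', z)$. Transcendence degree does not increase on passing to residue fields. Renaming $z$ as $y$ gives the result.
\end{proof}

Taking $j = 0$ and permuting the variables, we see that a $(C,D')$-good set is $(C,D)$-good whenever $D'$ is a multiple of $D$, entry by entry.

For the rest of this subsection and the next, let $X$ be $(C,D)$-good for all $D$. Let $e(D)$ be the least dimension of a $(C,D)$-good closed subset of $X$. By the Lefschetz principle, it does not change when $k$ is enlarged. We choose $D^0$ so that $e := e(D^0)$ is as large as possible. Then $e(D) = e$ for every multiple $D$ of $D^0$.

\begin{lemma}
\label{lemma zoom}
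If $\tau \in V_D(\Omega)$ is generic over $\Lambda$ and $\sigma$ is a lift of degree $\leq CD$, then $\trdeg(\sigma/\Lambda(x)) \geq e(D)$.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ and $\Lambda$ are algebraically closed. Let $\mathcal{W} \subset \A^n \times X$ be the closure over $\Lambda$ of the point $(x, \sigma)$. For general $p \in \Lambda^n$, the fibre $\mathcal{W}_p$ has dimension $\trdeg(\sigma/\Lambda(x))$. We show that it is $(C,D)$-good.

Consider the set of $\tau' \in V_D$ for which $(x, \tau', u) \in \mathcal{W}$ for some non-zero $u$ of degree $\leq CD$. It is closed and defined over $\Lambda$, and it contains $\tau$. So it is all of $V_D$. Given $\tau' \in V_D(\Lambda)$ and $s \in \Lambda^\times$, we apply this to $\tau'((x-p)/s)$ and change variables. We obtain a non-zero $u$ of degree $\leq CD$ with $(p + sx, \tau', u) \in \mathcal{W}$. The set of $s \in \A^1$ for which such a $u$ exists is closed, and so it contains $0$.
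\end{proof}

\begin{lemma}
\label{lemma generic}
Let $D$ be a multiple of $D^0$ and let $m > j(CD_n + 1)$. Let $W \subset X$ be irreducible and closed, of dimension $e$. Let $\tau \in V_{D[m]}(\Omega)$ be generic over $k$, with a lift $\sigma$ to $W$ of degree $\leq CD[m]$. If $\Lambda \subset \Omega$ has transcendence degree $\leq j$ over $k$, then $\sigma(p)$ is generic in $W$ over $\Lambda$ for general $p \in k^n$.
\end{lemma}

\begin{proof}
Lemmas \ref{lemma independence} and \ref{lemma zoom} give $\trdeg(\sigma/\Lambda(x)) = e$. Thus, the matrix obtained by applying the $\Lambda$-derivations of $\Omega$ to the affine coordinates of $\sigma$ has a non-zero minor of size $e$ in $\Omega(x)$. This minor does not vanish at a general $p \in k^n$.
\end{proof}

\subsection{Rationally connected subfamilies}

\begin{proposition}
\label{proposition subfamily}
Let $X \subset \A^r_k \times \PP^N_k$ be good. Then there is a good, irreducible, closed subvariety $\ov Y \subset \A^r_k \times \PP^{N'}_k$, with a morphism $\ov Y \to X$ over $\A^r$, whose generic fibre over $\A^r$ is smooth and rationally connected.
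\end{proposition}

\begin{proof}
\emph{Step 1: There is a good, irreducible $W \subset X$ of dimension $e$.}
Let $D^1 = D^0[m]$ with $m > e(CD^0_n + 1)$. Let $W$ be any irreducible $(C,D^1)$-good closed subset of dimension $e$, and let $\sigma$ be a lift to $W$, of degree $\leq CD^1$, of a generic point of $V_{D^1}$. We apply Lemma \ref{lemma generic} twice. First, $\sigma(p_0)$ is generic over $k$ for general $p_0 \in k^n$. Secondly, $\sigma(p)$ is generic over $k(\sigma(p_0))$ for general $p \in k^n$. Restricting $\sigma$ to the line through $p_0$ and $p$, we see that two general points of $W$ lie on an irreducible curve of degree $\leq (C+1)\sum_a D^1_a$ in the Segre embedding of $\PP^r \times \PP^N$. By Fact \ref{fact degree bound}, the closure of $W$ has bounded degree.

Consider the Chow variety of effective $e$-cycles of at most this degree on the closure of $X$. Let $G_\nu$ be the set of cycles whose support meets $X$ in a $(C, \nu!\,D^1)$-good set. The sets $G_\nu$ are closed and decreasing, and we have just seen that they are non-empty. So they have a common point. One component $W$ of the corresponding cycle is $(C, \nu!\,D^1)$-good for infinitely many $\nu$, and hence $(C,D)$-good for all $D$.

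\medskip
\emph{Step 2: Resolution.}
Let $\ov Y \to W$ be a projective resolution of singularities, embedded in some $\A^r \times \PP^{N'}$. The inverse map is given by polynomials of fixed degree. If $D$ is a multiple of $D^0$, this map is defined at the lifts of degree $\leq CD$ of a generic point of $V_D$, by Lemma \ref{lemma zoom}. So $\ov Y$ is $(C',D)$-good for such $D$, with $C'$ independent of $D$. Thus $\ov Y$ is good.

In particular, a general line in $\A^r$, parametrized by $y$, lifts to $\ov Y$ over $k(x)$, and hence over $k(y)$. Let $T' \to \A^r$ be the finite part of the Stein factorization of $\ov Y \to \A^r$. By Bertini's theorem, the preimage in $T'$ of a general line is irreducible. It has a rational section, so $T' \to \A^r$ has degree $1$. Thus, the generic fibre of $\ov Y$ is smooth and geometrically irreducible.

By Fact \ref{fact GHS}, there is a dominant rational map $\ov Y \dashrightarrow Q$ over $\A^r$, with rationally connected general fibres, such that $Q$ is projective over $\A^r$ and its generic fibre is not uniruled. It remains to prove that $\dim Q = r$. As in the use of triangles in \cite{GHMS}, we will compare the values obtained by following a section along different paths.

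\medskip
\emph{Step 3: Rigidity along lines.}
Let $D$ be a multiple of $D^0$ with all entries $\geq e + 3$. Put $j = rD_1 \cdots D_{n-1} + e$, choose $m > j(CD_n + 1)$, and let $V = V_{D[m]}$. Let $\Omega$ be the algebraic closure of $k(V)$ and let $\tau \in V(\Omega)$ be the generic point. Let $\sigma$ be a lift of $\tau$ to $W$ of degree $\leq CD[m]$, with image $q \in Q(\Omega(x))$. By Lemma \ref{lemma generic}, there is a dense open set $U \subset k^n$ such that $q(p)$ is defined and generic over $k$ for all $p \in U$.

For each $\delta \in V(\Omega)$ there is a unique $k$-derivation of $\Omega$ which takes the coefficients of $\tau$ to those of $\delta$. For $p \in U$, let $\Theta_p(\delta) \in T_{q(p)}Q$ be the derivative of $q(p)$ under this derivation. We claim the following, for distinct points $p, p' \in U$:
\begin{equation}
\label{equation rigidity}
\text{if $\delta$ vanishes on the line $\Gamma$ through $p$ and $p'$, and $\Theta_p(\delta) = 0$, then $\Theta_{p'}(\delta) = 0$.}
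\end{equation}
Indeed, let $\kappa \subset \Omega$ be the algebraic closure of the field generated over $k$ by $q(p)$ and the coefficients of $\tau|_\Gamma$. The derivation kills $\kappa$, so it suffices to show that $q(p')$ is defined over $\kappa$. If it is not, then spreading out $q|_\Gamma$ gives a positive-dimensional family of sections of $Q \times_{\A^r} \Gamma_\kappa \to \Gamma_\kappa$ through $q(p)$. By Fact \ref{fact bend and break}, a rational curve in a fibre passes through $q(p)$. This is impossible, since $q(p)$ is generic over $k$ and the generic fibre of $Q$ is not uniruled.

\medskip
\emph{Step 4: Comparison of paths.}
Fix $p_0 \in U$, and let $H_0$ be the hyperplane through $p_0$ on which $y$ is constant. The field $\Lambda$ generated by $q(p_0)$ and the coefficients of $\tau|_{H_0}$ has transcendence degree $\leq j$. By Lemma \ref{lemma generic}, $q(p)$ is generic over $\Lambda$ for general $p$.

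Let $G$ be a union of hyperplanes of the form $x_a = \text{constant}$, with at most two for each $a$. Let $I_G \subset V(\Omega)$ be the space of tuples vanishing on $G$. We claim that, for each $a$ and all but finitely many $c \in k$,
\begin{equation}
\label{equation image}
\Theta_{p_0}(I_{G \cup \{x_a = c\}}) = \Theta_{p_0}(I_G).
\end{equation}
Suppose that this fails for distinct values $c_0, \ldots, c_e$. Then there are non-zero linear forms $\ell_0, \ldots, \ell_e$ on $I_G$, all factoring through $\Theta_{p_0}$, such that $\ell_b(\delta)$ depends only on $\delta|_{x_a = c_b}$. Given $\delta \in I_G$, we can multiply $\delta|_{x_a = c_b}$ by an interpolation polynomial in $x_a$ of degree $\leq e + 2$ to get an element of $I_G$ which agrees with $\delta$ on $x_a = c_b$ and vanishes on $x_a = c_{b'}$ for $b' \neq b$. So the $\ell_b$ are linearly independent. This contradicts $\dim Q \leq e$.

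We now choose $c_1, \ldots, c_{n-1}, c', c_n \in k$ in this order, each one general. Put $p = (c_1, \ldots, c_n)$, $H_a = \{x_a = c_a\}$ and $H' = \{x_1 = c'\}$. Then $p \in U$, and $q(p)$ is generic over $\Lambda$. The sets $H_0 \cap H_a$ for $a < n$, $H_0 \cap H'$ and $H' \cap H_n$ all meet $U$. If $G$ is the union of $H_0, \ldots, H_n$ and $H'$, then $\Theta_{p_0}(I_G) = \Theta_{p_0}(I_{H_0})$ by \eqref{equation image}.

Let $\delta \in I_{H_0}$ satisfy $\Theta_{p_0}(\delta) = 0$ and $\delta(p) = 0$. The tuple
\[
\delta_n = \delta(c_1, \ldots, c_{n-1}, y) \cdot \frac{x_1 - c'}{c_1 - c'}
\]
vanishes on $H_0 \cup H' \cup H_n$, and $\delta - \delta_n$ vanishes on $H_1 \cap \cdots \cap H_{n-1}$. Substituting $c_a$ for $x_a$ one variable at a time, we can write $\delta - \delta_n = \sum_{a<n} \delta_a$ with $\delta_a \in I_{H_0 \cup H_a}$. For $a < n$, choose $\eta_a \in I_G$ with $\Theta_{p_0}(\eta_a) = \Theta_{p_0}(\delta_a)$. We subtract $\eta_a$ from $\delta_a$ and add it to $\delta_n$. After this, $\Theta_{p_0}(\delta_a) = 0$ for all $a \leq n$.

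For $a < n$, we join $p_0$ to $p$ by a line in $H_0$ followed by a line in $H_a$. For $a = n$, we use lines in $H_0$, $H'$ and $H_n$. The corners of these paths can be taken in $U$. So \eqref{equation rigidity} gives $\Theta_p(\delta_a) = 0$ for all $a$, and hence $\Theta_p(\delta) = 0$.

We have shown that every derivation of $\Omega$ over $\Lambda(\tau(p))$ kills $q(p)$. So $q(p)$ is algebraic over this field, and $\dim Q = \trdeg(q(p)/\Lambda) \leq r$.
\end{proof}

\subsection{Lifts over a complete field}

\begin{lemma}
\label{lemma complete}
Suppose that $L$ has a dense subfield $L_0$ of transcendence degree $n - 1$ over $k$. Let $X \subset \A^r_k \times \PP^N_k$ be good. Then every $\tau \in L[z]^r$ lifts to a point of $X(L(z))$.
\end{lemma}

\begin{proof}
Let $X$ be $(C,D)$-good for all $D$. We show that every $\tau$ of degree $< \delta$ has a lift of degree $\leq C\delta$. By Fact \ref{fact closed image}, we may assume that $\tau \in L_0[z]^r$. We identify $x'$ with a transcendence basis of $L_0/k$.

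The coefficients of $\tau$ lie in $k[x', \theta_0, 1/h]$ for some non-zero $h \in k[x']$ and some $\theta_0 \in L_0$ that is integral over $k[x']$, say of degree $\nu$. Put $\theta = \theta_0 + 1/h$. The equation of $\theta_0$ shows that $(h\theta - 1)^\nu \in h\,k[x', \theta]$. Hence $1/h \in k[x', \theta]$, and the coefficients of $\tau$ lie in $k[x', \theta] = k[x', y]/(f)$, where $f$ is irreducible and $\deg_y f = \nu$. We represent them by polynomials of degree $< b$ in $y$.

Let $\Omega \supset k$ be algebraically closed and let $E = \Frac(\Omega[x', y]/(f))$. Let $\tau^* \in E[z]^r$ have degree $< \delta^*$, and suppose that its coefficients are $\Omega$-linear combinations of those of $\tau$. We claim that $\tau^*$ has a lift of degree $\leq C(\delta^* + b/\nu)$.

To see this, let $\Omega_1$ be the algebraic closure of $\Omega(s)$, with an $s$-adic valuation. Using the chosen representatives and substituting $z = f/s$ in $\tau^*$, we get a tuple in $\Omega_1[x', y]$ of degree $< b + \nu\delta^*$ in $y$. It has a lift $u$ with $\deg_y u \leq C(b + \nu\delta^*)$. Let $R \subset \Omega_1(x')$ be the ring of the Gauss valuation. The subring $R[y,z]/(f - sz)$ of $\Omega_1(x')[y]$ is free over $R$ on the monomials $y^a z^j$ with $a < \nu$, and its reduction is $E[z]$. We expand $u$ in these monomials, scale it and reduce. This proves the claim.

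Now let $\Omega$ be the algebraic closure of $k(s')$, with an $s'$-adic valuation. This extends to a valuation on $E$ with residue field $k(x', \theta)$. Let $\tau^*$ be given by \eqref{equation teeth}, with parameter $s'$ and with all $\tau_l$ equal to $\tau$. By the claim and Lemma \ref{lemma teeth}, $\tau$ has a lift over $k(x',\theta)$ of degree $\leq C(m\delta + b/\nu)/m$. For large $m$, this is less than $C\delta + 1$.
\end{proof}

\section{Rationally connected varieties over affinoid curves}
\label{section affinoid}

In subsections \ref{subsection bounded}--\ref{subsection uniform}, no condition is imposed on $L$ beyond those in the Notation. Let $\Delta \in L^\circ[t_1, \ldots, t_r]$ be non-zero, and let $T \subset \A^r_L$ be the open set where it does not vanish. Let $Y \subset T \times \PP^N$ be a closed subscheme which is smooth over $T$, with rationally connected fibres of dimension $f$.

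\begin{theorem}
\label{theorem uniform}
There is an integer $M \geq 1$ with the following property. Let $\tau, \tau' \in A^r$ be such that $g := \pi\Delta(\tau)$ is non-zero and $\tau' \equiv \tau$ modulo $g^M A$. If $Y_{\tau'}(K) \neq \emptyset$, then $Y_\tau(K) \neq \emptyset$.
\end{theorem}

If $f = 0$, then $Y = T$ and there is nothing to prove. So we assume that $f \geq 1$.

\subsection{Bounded families of rational curves}
\label{subsection bounded}

We will work in $g$-adically complete $L^\circ$-algebras $R$, where $g$ is a non-zero-divisor and a multiple of $\pi$. For a vector $v$ with entries in $R[1/g]$, we write $v = O(n)$ if the entries lie in $g^{n-c}R$ for a \emph{constant} $c$. By this we mean an integer that depends only on $Y$ and on auxiliary choices made once for $Y$. We say that $v$ is \emph{bounded} if $v = O(0)$.

All the points of $T$ that we consider will be tuples $\tau \in R^r$ such that $\Delta(\tau)$ divides $g$. If $H \subset \A^m_T$ is a fixed closed subscheme, a fixed regular function on $H$ takes bounded values at bounded points over such a $\tau$. The following lemma is standard (compare \cite{Elkik}).

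\begin{lemma}
\label{lemma hensel}
Let $H \subset \A^m_T$ be a fixed closed subscheme, smooth over $T$, with ideal $I$ and a fixed set of equations. Fix a matrix $\Pi$ of regular functions on $H$ which projects $\cO_H^m$ onto $T_{H/T}$.
\begin{itemize}
\item[(a)] Suppose that $z$ is bounded and that the equations of $H$ are $O(n)$ at $(\tau, z)$. If $n$ exceeds a constant, there is a point of $H$ over $\tau$ of the form $z + O(n)$.
\item[(b)] If $z, z'$ are bounded points of $H$ over $\tau$ and $z' - z = O(n)$, then $(1 - \Pi(z))(z' - z) = O(2n)$.
\end{itemize}
\end{lemma}

\begin{proof}
By smoothness, there is a $T$-endomorphism $\rho$ of $\A^m_T$ which is the identity modulo $I$ and satisfies $\rho^*I \subset I^2$. Then $\rho(z) = z + O(n)$, and the equations are $O(2n)$ at $\rho(z)$. The iterates of $\rho$ converge to the point required in (a). For (b), note that the entries of $(1 - \Pi(z))(z' - z)$ lie in the square of the ideal of the diagonal of $H \times_T H$.
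\end{proof}

Let $Y_j \subset Y$ be the affine chart on which the $j$-th homogeneous coordinate is $1$. Consider the scheme of morphisms $\phi$ from $\PP^1$ to the fibres of $Y \to T$ such that $\phi(0) \in Y_j$ and $\phi^*T_{Y/T}$ is ample. Evaluation at $0$ makes it smooth over $Y_j$ (see \cite[II.1.7 and II.3.5]{Kollar-book}). We cover these $N+1$ schemes by a sequence $H_1, H_2, \ldots$ of affine open sets. We embed each of them in an affine space over $T$, in such a way that the coordinates include the coefficients of the polynomials $\phi_0, \ldots, \phi_N$ defining $\phi$, normalized by $\phi_j(0) = 1$. For a point $h$ of one of these schemes, we write $h(z) = (\phi_a(z)/\phi_j(z))_a$.

\begin{lemma}
\label{lemma curves}
There is a constant $c$ with the following property. Let $R \supset L^\circ$ be a henselian valuation ring and let $g \in \pi R$ be a non-zero non-unit. Let $(\tau, s)$ be a point of $Y_j$ with coordinates in $R$, such that $\Delta(\tau)$ divides $g$. Then there are points $h_1, \ldots, h_f$ of $H_1 \sqcup \cdots \sqcup H_c$ over $(\tau,s) \in Y_j$, and a left inverse $B$ of the matrix with columns $h_b'(0)$, such that the $h_b$ and $B$ have coordinates in $g^{-c}R$.
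\end{lemma}

\begin{proof}
Suppose that there is a counterexample for every $c$, with the same $j$. Let $(R, g, \tau, s)$ be a non-principal ultraproduct of these counterexamples. Then $R$ is a henselian valuation ring. So is $R' = R[1/g]$, which is its localization at the prime $\mathfrak{p} = \bigcap_n g^nR$. The ring $R'$ contains $L$, and $(\tau, s) \in Y_j(R')$. The residue field $\kappa$ of $R'$ has the non-trivial henselian valuation ring $R/\mathfrak{p}$, so it is large.

By Fact \ref{fact large}, there is a morphism $\phi$ over $\kappa$, with ample pulled-back tangent bundle, such that $\phi(0)$ is the reduction of $s$. The space of such morphisms is smooth. The map $\phi \mapsto \phi'(0)$ on it is also smooth, since $H^1(\PP^1, \phi^*T_{Y/T}(-2)) = 0$. As $\kappa$ is large, we can therefore find $f$ such morphisms over $\kappa$ whose derivatives at $0$ are linearly independent. By Hensel's lemma they lift to $R'$-points $h_1, \ldots, h_f$ over $(\tau, s)$, and the matrix of the $h_b'(0)$ has a left inverse over $R'$.

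These data involve finitely many of the schemes $H_\nu$ and finitely many elements of $R[1/g]$. So the conclusion holds in the ultraproduct for some $c$. By \L o\'s's theorem, it holds with this $c$ in almost all factors, which is a contradiction.
\end{proof}

\subsection{A linear problem}

Let $S \to \Spf A$ be an admissible blowup, let $\cE$ be a vector bundle on $S$ and let $g \in A$. Let $U_0 \subset S$ be a dense affine open set on which $g$ divides a power of $\pi$. Suppose that $\epsilon_1, \ldots, \epsilon_q \in \cE(U_0)$ generate a submodule containing $g^c\cE(U_0)$.

Choose disjoint finite sets $\Sigma_1, \ldots, \Sigma_q$ of closed points of $U_0$, each of which meets every irreducible component of $S$. Let $\Sigma$ be their union and put $U = S \setminus \Sigma$. The open sets $U$ and $S \setminus \Sigma_b$ are affine, since their special fibres are curves without proper components. For $P \in \Sigma_b$, put $\epsilon_P = \epsilon_b$. Choose an affine open set $V_P \subset U_0$ with $V_P \cap \Sigma = \{P\}$, small enough that $W_P = V_P \setminus \{P\}$ is the locus where some $w_P \in \cO(V_P)$ is invertible.

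\begin{lemma}
\label{lemma linear}
Let $\cM = \bigoplus_P \cE(W_P)$. For some $l \geq 0$, the image of the map
\begin{align*}
\partial_l: \cE(U) \oplus \bigoplus_P \big(\cE(V_P) \oplus \cO(V_P)\big) & \to \cM, \\
(\xi, (\xi_P, \theta_P)_P) & \mapsto (\xi_P + \theta_P w_P^{-l}\epsilon_P - \xi)_P
\end{align*}
contains $g^c\cM$.
\end{lemma}

\begin{proof}
First, we claim that for every $\zeta \in \cM$ there is an $l$ such that $g^c\zeta \in \im \partial_l + \pi g^c\cM$. Choose $n$ such that $\pi g^c$ divides $\pi^n$ on $U_0$. It suffices to work on the scheme $S_n$. Write $g^c\zeta_P = \sum_b f_{P,b}\,\epsilon_b$ with $f_{P,b} \in \cO(W_P)$. We treat each $b$ separately.

On the affine scheme $S_n \setminus \Sigma_b$, choose a function $\alpha$ which vanishes on the finite set $S \setminus U_0$ and at no point of $\Sigma \setminus \Sigma_b$. Replacing $\alpha$ by a power, we may assume that $\alpha\epsilon_b$ extends from $U_0 \setminus \Sigma_b$ to a section $\tilde\epsilon$ on $S_n \setminus \Sigma_b$. Since this scheme is affine, $\cO(U)$ surjects onto the sum of the modules $\cO(W_P)/\cO(V_P)$ for $P \in \Sigma \setminus \Sigma_b$. The function $\alpha$ acts invertibly on these modules. So there is a $\beta \in \cO(U)$ such that $f_{P,b} - \alpha\beta$ extends to $V_P$ for all such $P$. Then $f_{P,b}\,\epsilon_b - \beta\tilde\epsilon$ extends to $V_P$ if $P \notin \Sigma_b$, and is of the form $\theta_P w_P^{-l}\epsilon_P$ if $P \in \Sigma_b$. This proves the claim.

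Next, let $\partial$ be the restriction of $\partial_l$ to the tuples with all $\theta_P = 0$. Its cokernel modulo $\pi$ is $H^1(S_1, \cE)$, which is a finitely generated $A$-module. Indeed, $S_1$ is projective over $A/\pi$ and of dimension $1$, so two forms without a common zero define a finite morphism $S_1 \to \PP^1_{A/\pi}$. The direct image of $\cE$ is a quotient of a finite sum of line bundles, and $H^1$ is right exact on $\PP^1$.

Choose $l$ large enough for lifts to $\cM$ of a finite set of generators. Then
\[
g^c\cM \subset \im \partial_l + \pi g^c\cM.
\]
The source of $\partial_l$ is $\pi$-adically complete, so the lemma follows by successive approximation.
\end{proof}

\subsection{Deformation of rational points}
\label{subsection uniform}

We need some further choices, which depend only on $Y$. Let $\tilde Y$ be the $T$-scheme of idempotent matrices of size $N+1$ and rank $1$ whose image is a point of $Y$. It is affine, and smooth over $Y$. (This is Jouanolou's construction.) Fix a surjection
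\[
\lambda: \cO_Y(-m)^{\oplus \mu} \to T_{Y/T}.
\]
On each $Y_j$ we fix a right inverse $\varrho$ of $\lambda$. On $\tilde Y$ and on each $H_\nu$, we fix a lift of $\lambda$ to the relative tangent bundle over $T$. All these maps are given by matrices of regular functions. In the case of $\tilde Y$, we regard $\cO(-m)$ as the image of the $m$-th tensor power of the idempotent.

\begin{proof}[Proof of Theorem \ref{theorem uniform}]
Since $M \geq 1$, the element $\Delta(\tau')$ is a unit multiple of $\Delta(\tau)$ in $A$, and so it divides $g$. Let $\sigma = (u_0 : \cdots : u_N)$ be a $K$-point of $Y_{\tau'}$. As $A[1/\pi]$ is a principal ideal domain, we may assume that the $u_a$ lie in $A$ and generate an ideal containing a power of $\pi$. None of the constants below will depend on $\tau$, $\tau'$ or $\sigma$.

\medskip
\emph{Step 1: Choice of a model.}
Let $x \in \mathbb{D}$. For each $j$ such that $|u_j(x)|$ is maximal, we apply Lemma \ref{lemma curves} to the ring $\cO_x^+$ of Fact \ref{fact henselian} and to the point $\sigma$ of $Y_j$. The resulting coordinates, multiplied by $g^{c+1}$, have absolute value $< 1$ at $x$. So they are power-bounded near $x$. By compactness, $\mathbb{D}$ is covered by finitely many strictly affinoid domains, on each of which some $|u_j|$ is maximal and such data are defined.

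By Fact \ref{fact models}, there is an admissible blowup $S$ on which all these power-bounded functions are regular, and on which the $u_a$ generate an invertible ideal $\cL$. Let $U_0 \subset S$ be a dense affine open set which is a disjoint union of irreducible pieces, each contained in one of the domains. We remove from it the specializations of the zeros of $g$, so that $g$ divides a power of $\pi$ on $U_0$. On each piece, some $u_j$ generates $\cL$. There we have bounded curves $h_1, \ldots, h_f$ with $h_b(0) = \sigma$, and a bounded left inverse $B$ of the matrix of the $h_b'(0)$.

Put $\cE = (\cL^{-m})^{\oplus \mu}$. On each piece, it is trivialized by $u_j$, and any section $\epsilon$ satisfies
\[
\epsilon = (1 - \varrho\lambda)\epsilon + \sum_b (B\lambda\epsilon)_b\, \varrho(h_b'(0)).
\]
Consider the $f$ vectors $\varrho(h_b'(0))$ and the $\mu$ columns of $1 - \varrho\lambda$. Multiplying them by a constant power $g^{c_1}$, we get sections $\epsilon_1, \ldots, \epsilon_{f+\mu}$ of $\cE$ on $U_0$. They generate a submodule containing $g^{c_2}\cE(U_0)$, for a constant $c_2$. We choose $\Sigma$, $U$, $V_P$, $W_P$, $w_P$ and $l$ as in Lemma \ref{lemma linear}, with each $V_P$ inside one piece. For each $P$, one of the curves, which we call $h_P^0$, satisfies
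\[
\lambda(\epsilon_P) = \gamma_P \cdot (h_P^0)'(0) \quad \text{with } \gamma_P \in \{0, g^{c_1}\}.
\]
As $U$ is affine, there are $v_a \in \cL^{-1}(U)$ with $\sum u_a v_a = 1$. The matrix $E^0 = (u_a v_b)$ has entries in $\cO(U)$, and it is a point of $\tilde Y$ over $\sigma$.

The rings $\cO(U)$, $\cO(V_P)$ and $\cO(W_P)$ are $\pi$-adically complete, and hence $g$-adically complete. The element $g$ is a non-zero-divisor in them. So the conventions of subsection \ref{subsection bounded} apply.

\medskip
\emph{Step 2: The gluing equation.}
We consider tuples $z = (E, (h_P, \theta_P)_P)$. Here $E$ is a point of $\tilde Y$ over $\cO(U)[1/g]$, $h_P$ is a point over $\cO(V_P)[1/g]$ of the scheme $H_\nu$ containing $h_P^0$, and $\theta_P \in \cO(V_P)$. The tuple $z^0 = (E^0, (h_P^0, 0)_P)$ lies over $\tau'$. Let $Y_j$ be the chart used on $V_P$, and let $s_P = (u_a/u_j)_a$. We define a vector over $\cO(W_P)[1/g]$ by
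\[
\cD(z)_P = h_P(\theta_P w_P^{-l}) - \frac{E s_P}{(E s_P)_j}.
\]
We want to find a $z$ over $\tau$ with $\cD(z) = 0$.

The denominators in $\cD$ are equal to $1$ at $z^0$, and $w_P$ is a unit on $W_P$. Thus, $\cD(z)$ is defined if $z \equiv z^0$ modulo $g^a$ and $a$ exceeds a constant. Let $d\cD$ be the differential of this formula at $z^0$, in the ambient coordinates. If $z$ and $z'$ are both congruent to $z^0$ modulo $g^a$ and $z' - z = O(n)$, Taylor's formula gives
\begin{equation}
\label{equation taylor}
\cD(z') - \cD(z) = d\cD(z' - z) + O(n + a).
\end{equation}

Suppose that for each $P$ we are given a vector $\zeta_P = O(n)$ over $\cO(W_P)[1/g]$, tangent to the fibre of $Y_j$ at $\sigma$. By Lemma \ref{lemma linear}, we have $(\varrho\zeta_P)_P = \partial_l(\xi, (\xi_P, \theta_P)_P)$, where $\xi$, $\xi_P$ and $\theta_P$ are $O(n)$. Applying $\lambda$, we get
\[
\zeta_P = \lambda\xi_P + \gamma_P\theta_P w_P^{-l}(h_P^0)'(0) - \lambda\xi.
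\]
We now use the chosen lifts of $\lambda$ to $\tilde Y$ and $H_\nu$. They give a vector $\eta$, tangent at $z^0$ to the fibres over $T$, such that
\begin{equation}
\label{equation solve}
d\cD(\eta) = (\zeta_P)_P \quad \text{and} \quad \eta = O(n).
\end{equation}
The constants in \eqref{equation taylor} and \eqref{equation solve} do not depend on $S$, $\Sigma$ or $l$.

\medskip
\emph{Step 3: Iteration.}
Suppose that $z$ lies over $\tau$, that $z \equiv z^0$ modulo $g^a$ and that $\cD(z) \equiv 0$ modulo $g^n$. Assume that $M \geq a$, and that $a$ and $n - a$ exceed a suitable constant. Each $\cD(z)_P$ is a difference of two points of $Y_j$ over $\tau$, both of the form $\sigma + O(a)$. By Lemma \ref{lemma hensel}(b),
\[
\cD(z)_P = \Pi(\sigma)\cD(z)_P + O(n + a).
\]
We solve \eqref{equation solve} for $\zeta_P = -\Pi(\sigma)\cD(z)_P$. The vector $\eta$ is tangent at $(\tau', z^0)$, and this point is congruent to $(\tau, z)$ modulo $g^a$. So the equations of $\tilde Y$ and of the $H_\nu$ are $O(n + a)$ at $(\tau, z + \eta)$. Lemma \ref{lemma hensel}(a) gives a tuple $z' = z + \eta + O(n + a)$ over $\tau$. By \eqref{equation taylor}, there is a constant $c_3$ such that
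\[
z' \equiv z \pmod{g^{n - c_3}} \qquad \text{and} \qquad \cD(z') \equiv 0 \pmod{g^{n + a - c_3}}.
\]
We fix a sufficiently large constant $a > c_3$ and require that $n \geq a + c_3$. Then $z'$ satisfies the same hypotheses as $z$, with $n + 1$ in place of $n$.

To start the iteration, note that the equations are $O(M)$ at $(\tau, z^0)$. By Lemma \ref{lemma hensel}(a), there is a tuple $z = z^0 + O(M)$ over $\tau$, and then $\cD(z) = O(M)$. Thus, the hypotheses hold if $M$ is a sufficiently large constant. The iteration converges to a tuple $z$ over $\tau$ with $\cD(z) = 0$.

The image of $E$ and the vectors $h_P(\theta_P w_P^{-l})$ are meromorphic maps to $\PP^N$ on the generic fibres of $U$ and of the $V_P$. These are smooth curves, so the maps extend to morphisms. They agree on the overlaps, because $V_P \cap U = W_P$ and $V_P \cap V_{P'} \subset U$ for $P \neq P'$. So they glue to a morphism $\mathbb{D} \to \PP^N$. As line bundles on $\mathbb{D}$ are trivial, this morphism is given by elements of $A[1/\pi]$. They satisfy the equations of $Y_\tau$, and so $Y_\tau(K) \neq \emptyset$.
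\end{proof}

\subsection{The $C_{i+1}$ property}

We can now prove Theorem \ref{main theorem}, which we restate.

\begin{theorem}
Suppose that $L$ has a dense subfield of transcendence degree $\leq i$ over $k$. Then the fraction field of any one-dimensional integral $L$-affinoid algebra is $C_{i+1}$.
\end{theorem}

\begin{proof}
We may assume that the transcendence degree is exactly $i$. By Noether normalization, the field in question is a finite extension of $K$. So it suffices to show that $K$ is $C_{i+1}$ (see \cite{Lang} and \cite{Nagata}). Put $n = i + 1$. Let $F$ be a non-zero form of degree $d$ in $N > d^n$ variables, with coefficients in $A$.

Let $K_0 \subset K$ be the field generated over $k$ by $y$ and the coefficients of $F$. Choose a transcendence basis $\tau = (\tau_1, \ldots, \tau_r)$ of $K_0/k$ from among these generators. We use it to identify $k(\tau)$ with the function field of $\A^r_k$. Write $K_0 = k(\tau, \theta)$, where $\theta$ is integral over $k[\tau]$ of degree $\nu$. After scaling, we may assume that $F$ has coefficients in $k[\tau, \theta]$. Substituting $u_a = \sum_{b < \nu} u_{ab}\theta^b$, we get
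\[
F(u) = \sum_{b < \nu} G_b\,\theta^b,
\]
where the $G_b$ are forms of degree $d$ over $k[\tau]$ in the $\nu N$ variables $u_{ab}$. Let $X \subset \A^r_k \times \PP^{\nu N - 1}_k$ be their common zero set.

We claim that there is an irreducible variety $\ov Y$, projective over $\A^r_k$, with the following properties:
\begin{itemize}
\item[(A)] Its generic fibre is smooth and rationally connected, and maps to that of $X$.
\item[(B)] If $\tau' \in L[y]^r$ lies in the open set over which $\ov Y$ is smooth, then $\ov Y_{\tau'}(L(y)) \neq \emptyset$.
\end{itemize}
Suppose that $i \geq 1$. Let $c$ bound the degrees in $\tau$ of the coefficients of the $G_b$. To find a lift of degree $\leq CD$ of a point of $V_D(k)$, we must solve at most $\nu\prod_a((dC + c)D_a + 1)$ homogeneous equations in $\nu N\prod_a(CD_a + 1)$ unknowns. If $(d + c/C)^n < N$, there are more unknowns than equations. So $X$ is good, and the claim follows from Proposition \ref{proposition subfamily} and Lemma \ref{lemma complete}.

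If $i = 0$, then $L$ is algebraically closed. Since $\nu d < \nu N$, the generic fibre of $X$ contains a degeneration of smooth Fano complete intersections, and these are rationally connected. So Fact \ref{fact HX} and resolution of singularities give (A). Rational connectedness is preserved in smooth, proper families in characteristic $0$ (see \cite{KMM}), and so Fact \ref{fact GHS} gives (B).

In either case, choose a non-zero polynomial $\Delta$ over $k$ such that $\ov Y$ is smooth, with rationally connected fibres, over the set where $\Delta \neq 0$. We have $\Delta(\tau) \neq 0$, since the $\tau_a$ are algebraically independent over $k$. We extend scalars to $L$ and scale $\Delta$ so that its coefficients lie in $L^\circ$. Let $M$ be given by Theorem \ref{theorem uniform}, and let $g = \pi\Delta(\tau)$.

By Weierstrass preparation, $\Delta(\tau)$ is the product of a unit of $L\langle y \rangle$ and a Weierstrass polynomial $P$. By Weierstrass division, $\tau = \alpha + P^M\beta$ with $\alpha \in L[y]^r$ and $\beta \in L\langle y \rangle^r$. Let $\tau' = \alpha + P^M\beta'$, where $\beta' \in L[y]^r$ is close enough to $\beta$ that $\tau' \equiv \tau$ modulo $g^MA$. Then $\Delta(\tau') \neq 0$. By (B), the fibre $\ov Y_{\tau'}$ has a point over $L(y) \subset K$. Theorem \ref{theorem uniform} now shows that $\ov Y_\tau(K) \neq \emptyset$.

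Finally, let $Z$ be the generic fibre of $\ov Y$ over $k(\tau)$, so that $\ov Y_\tau = Z_K$. By (A), the forms $G_b$ have a non-trivial common zero $(u_{ab})$ in the function field of $Z$. Since $Z$ is geometrically irreducible, $1, \theta, \ldots, \theta^{\nu - 1}$ remain linearly independent over this field. So the elements $u_a = \sum_b u_{ab}\theta^b$ are not all zero, and they define a rational map from $Z_{K_0}$ to the projective hypersurface $F = 0$. The variety $Z_K$ is smooth and irreducible, and it has a $K$-point. By the Lang--Nishimura lemma, the hypersurface has a $K$-point as well.
\end{proof}

\begin{remark}
We do not prove Theorem \ref{main theorem} for every complete $C_i$ field. The hypothesis on the dense subfield is needed only for property (B), because Proposition \ref{proposition subfamily} requires an algebraically closed field of constants. The assumption that $L$ has characteristic $0$ is used throughout, for resolution of singularities and for the separability of families of rational curves.
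\end{remark}

\end{document}
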